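\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\def\PGL{\mathrm{PGL}}\def\SL{\mathrm{SL}}\def\Fl{\mathrm{Fl}}
\def\IC{\mathrm{IC}}\def\IH{\mathit{IH}}\def\pH{{}^p\mathcal H}
\def\bA{\mathbb A}\def\bC{\mathbb C}\def\bG{\mathbb G}\def\bH{\mathbb H}
\def\bP{\mathbb P}\def\bQ{\mathbb Q}\def\bR{\mathbb R}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cE{\mathcal E}\def\cH{\mathcal H}
\def\cK{\mathcal K}\def\cL{\mathcal L}\def\cY{\mathcal Y}\def\cZ{\mathcal Z}
\def\fb{\mathfrak b}\def\fc{\mathfrak c}\def\fg{\mathfrak g}
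\def\fh{\mathfrak h}\def\fs{\mathfrak s}\def\ft{\mathfrak t}
\def\eps{\varepsilon}

\begin{document}
\title[Order of vanishing of the intersection form]{The intersection form on moduli spaces of $G$-Higgs bundles vanishes to order exactly $\rk(G)(g-1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Heinloth proved that the intersection form on the moduli space of $\PGL_n$-Higgs bundles of coprime degree is zero. We determine the order of this vanishing for every semisimple group $G$ and every degree: the $\bG_m$-equivariant intersection form on intersection cohomology is divisible by exactly the $\rk(G)(g-1)$-th power of the equivariant parameter. This follows from a sharp bound for the stalks of the perverse sheaves occurring in the Hitchin fibration, valid at every point of the Hitchin base. The main tool is Morse theory for the area of cameral curves.
\end{abstract}
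\maketitle

Let $C$ be a smooth projective complex curve of genus $g\geq2$ with canonical bundle $\Omega$, and let $G\neq1$ be a connected semisimple group. We write $M$ for the coarse moduli space of semistable $G$-Higgs bundles $(\cE,\theta)$ of a given topological type $d$. Variants with fixed determinant, such as twisted $\SL_n$-Higgs bundles, are allowed. In general $M$ is singular, so we use intersection cohomology. Scaling $\theta$ defines an action of $\bG_m$, and the intersection form of $M$ is the value at $t=0$ of an equivariant form
$$\IH^*_{c,\bG_m}(M)\times \IH^*_{c,\bG_m}(M)\longrightarrow H^*(B\bG_m)=\bQ[t].$$
Throughout the article we put $m:=\rk(G)(g-1)$.

\begin{theorem}\label{main}
For all $G$ and $d$, the values of the equivariant intersection form generate the ideal $(t^m)$. In other words, the map $\IH^*_{c,\bG_m}(M)\to\IH^*_{\bG_m}(M)$ is divisible by $t^m$ and not by $t^{m+1}$.
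\end{theorem}

For $\PGL_n$ and $(n,d)=1$, divisibility by $t$ is the conjecture of Hausel and Rodriguez-Villegas \cite{HRV}, proved by Heinloth \cite{He}. The case $n=2$ is due to Hausel \cite{Ha}, and Mauri--Migliorini removed the condition on the degree \cite[Corollary 3.11]{MM}.

Theorem \ref{main} also contains a second known vanishing theorem. Suppose that semistability and stability agree, and let $N\subset M$ be the locus $\theta=0$. For $\gamma\in H^*(N)$ the pairing of $[N]$ with $\gamma\cap[N]$ is $\sum_i t^{\dim N-i}\int_N\gamma\, c_i(T^*N)$. Hence the top $m$ rational Chern classes of $N$ vanish. This is the Newstead--Ramanan conjecture, proved in this generality by Teleman--Woodward \cite[Theorem 7.1]{TW}.

We will deduce Theorem \ref{main} from a stronger result on the Hitchin map $h\colon M\to\cA$. As explained in \cite{He}, the ordinary intersection form is zero if and only if $Rh_*\IC_M$ has no summand supported at $0$. This says that $\cH^0(K)_0=0$ for its perverse cohomology sheaves $K$.

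\begin{theorem}\label{stalks}
Every perverse cohomology sheaf $K$ of $Rh_*\IC_M$ satisfies $\cH^i(K)=0$ on all of $\cA$ for $i>-m$. For at least one of them $\cH^{-m}(K)_0\neq0$.
\end{theorem}

For $\PGL_n$ in coprime degree, the stalk at $0$ can also be approached through the P=W theorem \cite{MS,HMMS} and Mellit's cell decomposition \cite{Me}. Su's recent P=W theorem for reductive groups \cite{Su} concerns punctured curves with generic monodromy and excludes strictly semistable points. We use none of these results.

The proof begins with a device familiar from \cite{HMMS,Su}. We allow a pole at a point $x\in C$, add a flag, and deform the residue to $s\tau$, where $\tau$ is generic. This gives Hitchin bases $B_s\cong B_0\times\{s\}$ with $\cA\subset B_0$. For $a\in B_s$ with $s\neq0$, the holomorphic forms on the normalized cameral curve define a subspace $D_a\subset T_aB_s$ of dimension at least $m$. The singular support of the direct image annihilates these subspaces. The upper bound in Theorem \ref{stalks} then follows from an improvement of Artin's vanishing theorem by $m$ degrees.

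\begin{theorem}\label{artin}
Let $a_0\in B_0$. Let $U$ be a sufficiently small open ball around $a_0$, let $U'\subset U$ be a sufficiently small concentric ball, and let $s>0$ be sufficiently small. If $K$ is a perverse sheaf on $B_s$ whose singular support annihilates the spaces $D_a$, then
$$H^i(U\times\{s\},K)\longrightarrow H^i(U'\times\{s\},K)$$
is zero for $i>-m$.
\end{theorem}

Our Morse function is the regularized area of the cameral curve, minus a linear combination of periods. The motivation is that the potential of a special K\"ahler metric is convex in flat coordinates \cite{Hi}. The regularized area was used by Eynard--Oukassi \cite{EO} to construct Boutroux curves, which are its critical points.

There are two difficulties. The area is not smooth along the discriminant, and we have no control of the singularities that occur at critical points. We get around this by taking a product with $\bP^m$ and making the function plurisubharmonic near each critical point. The other difficulty concerns sharpness. Witten's volume formula gives a class in the extremal degree on the space with a flag, and we have to show that this class is seen by $M$ and not only by its singular strata.

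Section 1 derives Theorems \ref{main} and \ref{stalks} from Theorem \ref{artin}. Section 2 proves Theorem \ref{artin}. From Section 1 it needs only the notation and Lemma \ref{Da}(1),(2).

\section{The equivariant intersection form}

\subsection{Conventions and the order of vanishing}
Coefficients are rational. To include fixed determinants, choose a connected reductive group $\widehat G$ with derived group $G$, and a $\widehat G/G$-bundle on $C$. A \emph{$G$-bundle} will mean a lift of this bundle to $\widehat G$, and $\ad(\cE)$ is the associated bundle with fibre $\fg$. For $\widehat G=G$ these are the usual notions.

We write $\ft$ for the Cartan algebra, $W$ for the Weyl group, $R^+$ for the positive roots and $\Fl$ for the flag variety. The Chevalley map is $c\colon\fg\to\fc=\ft/W$, with degrees $d_i$. The space $M$ is irreducible of dimension $2(g-1)\dim G$, its stable locus is dense, and $h\colon M\to\cA=\bigoplus H^0(C,\Omega^{d_i})$ is projective. For these facts, and for the moduli spaces with poles used below, see \cite{Si} and \cite[Theorem C]{dCFFM}.

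Let $K$ be an equivariant complex on a vector space on which $\bG_m$ acts with positive weights. Its stalk and costalk at $0$ compute its cohomology and its cohomology with compact supports. We put
$$\ord(K):=\min\{k\mid \cH^{-k}(\pH^jK)_0\neq0\text{ for some }j\}.$$
This number does not decrease when we pass to a direct summand. It is additive for exterior products, and it is preserved by direct image under finite equivariant maps.

\begin{proposition}\label{order}
The values of the equivariant intersection form generate the ideal $(t^k)$, where $k=\ord(Rh_*\IC_M)$.
\end{proposition}

\begin{proof}
We follow the treatment of cones in \cite[\S14]{BL}. By the equivariant decomposition theorem, $Rh_*\IC_M$ is a sum of shifts of simple equivariant perverse sheaves $K$. Put $R=H^*_{\bG_m}(\cA,K)$ and $R_c=H^*_{c,\bG_m}(\cA,K)$. If $K$ is supported at $0$, then $R_c=R$ is free.

Otherwise the stalk of $K$ at $0$ lies in degrees $\leq-1$ and the costalk in degrees $\geq1$. So $R\to Q:=H^*_{\bG_m}(\cA-\{0\},K)$ is an isomorphism in degrees $\leq-1$. Hard Lefschetz on the weighted projective space of $\cA$ \cite[6.2.10]{BBD} gives isomorphisms $t^k\colon Q^{-1-k}\to Q^{-1+k}$. Hence $R\to Q$ is onto, with kernel $R_c$.

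Multiplication by $t$ is injective on $R^i$. For $i\leq-2$ this follows from hard Lefschetz, and for $i\geq-1$ the kernel is a quotient of $\cH^{i+1}(K)_0=0$. Thus $R$ and $R_c$ are free, and $\cH^*(K)_0=R/tR=Q/tQ$. The Lefschetz decomposition now reads
$$R/R_c\cong\bigoplus_k\cH^{-k}(K)_0\otimes\bQ[t]/(t^k).$$
So the elementary divisors of $\IH^*_{c,\bG_m}(M)\to\IH^*_{\bG_m}(M)$ are the $t^k$, with multiplicities $\sum_j\dim\cH^{-k}(\pH^jRh_*\IC_M)_0$. The two free modules are dual by Poincar\'e duality, which proves the claim.
\end{proof}

\subsection{A smooth family of parabolic Higgs bundles}
Fix $x\in C$ and identify $\ft$ with $\ft^*$ by the Killing form. Choose a regular dominant element $\tau\in\ft_\bR$ of the root lattice such that
\begin{equation}\label{generic}
\tau\text{ is not orthogonal to any $W$-conjugate of a fundamental coweight.}
\end{equation}
The fixed space $\ft^{W'}$ of a subgroup $W'\subset W$ is spanned by such conjugates. So $\tau$ is not orthogonal to $\ft^{W'}$ unless this space is zero.

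Let $M_x$ be the moduli space of semistable pairs $(\cE,\theta)$ of type $d$ with $\theta\in H^0(\ad(\cE)\otimes\Omega(x))$. It contains $M$ as a closed subvariety, and its Hitchin map $h\colon M_x\to\cA_x=\bigoplus H^0(\Omega(x)^{d_i})$ is projective. Put
$$\cB=\{(a,s)\in\cA_x\times\bA^1\mid a(x)=c(s\tau)\}.$$
A graded splitting of $\cA_x\to\fc$ identifies $\cB$ with $B_0\times\bA^1$. The fibres $B_s$ are affine spaces of dimension
$$r:=(g-1)\dim G+|R^+|=m+(2g-1)|R^+|.$$

Consider tuples $(\cE,\theta,\fb,s)$, where $(\cE,\theta)$ is a semistable pair, $\fb\subset\ad(\cE)_x$ is a Borel subalgebra containing the residue of $\theta$, and the residue maps to $s\tau\in\ft=\fb/[\fb,\fb]$. An element $\nu$ of the root lattice defines a line bundle $\cL_\nu$ on the stack of these tuples. We fix signs so that $\cL_\tau$ is ample along $\Fl$.

The space of semistable pairs with a trivialization at $x$ is affine over $M_x$, with quotient $M_x$. We can therefore apply geometric invariant theory relative to $M_x\times\bA^1$. Let $\cY$ be the open substack of $\cL_\tau$-semistable tuples. It contains all tuples with $(\cE,\theta)$ stable, and its moduli space is projective over $M_x\times\bA^1$. We obtain $\bG_m$-equivariant maps
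$$f\colon\cY\to\cB,\qquad f_s\colon\cY_s\to B_s,\qquad \pi\colon\cY_0\to M_x.$$

\begin{lemma}\label{smooth}
The stack $\cY$ is Deligne--Mumford, and smooth over $\bA^1$ of relative dimension $2r$. The maps $f$ and $\pi$ are proper.
\end{lemma}

\begin{proof}
If some stabilizer is infinite, then the stabilizer of some closed point contains a torus $S\neq1$. This torus reduces $(\cE,\theta)$ to the Levi subgroup $L=Z_G(S)$. It lies in a maximal torus of the Borel subgroup of $\fb$, and so does $Z(L)^\circ$. Hence $Z(L)^\circ$ fixes the tuple. By \eqref{generic} it acts non-trivially on the fibre of $\cL_\tau$, which contradicts semistability. So all stabilizers are finite, and properness follows.

Let $\ad_\fb\subset\ad(\cE)$ be the sheaf of sections with value in $\fb$ at $x$. Deformations relative to $\bA^1$ are governed by the self-dual complex \cite{BiR}
$$\cK=[\,\ad_\fb\xrightarrow{[\ ,\theta]}\ad_\fb^\vee\otimes\Omega\,].$$
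We have just seen that $\bH^0(\cK)=0$. Hence $\bH^2(\cK)=0$ and $\dim\bH^1(\cK)=2r$.
\end{proof}

\begin{lemma}\label{summand}
The complex $P:=R\pi_*\bQ[2r]$ is a semisimple perverse sheaf, and $\IC_M$ is one of its summands.
\end{lemma}

\begin{proof}
For $s\neq0$ the pair $(\cE,\theta)$ has no reduction to a maximal parabolic subgroup. Indeed, a non-trivial character of that subgroup would turn $\theta$ into a one-form whose only residue is non-zero, by \eqref{generic}. So the pair is stable, and $\fb$ is determined by the residue. Thus $\cY\to M_x\times\bA^1$ has finite fibres over $s\neq0$. By Lemma \ref{smooth}, $P$ is therefore the complex of nearby cycles of a perverse sheaf. It is semisimple by the decomposition theorem.

The residue map from the stack of stable pairs to $[\fg/G]$ is smooth, since its obstruction space is dual to the Lie algebra of $\Aut(\cE,\theta)$. Over this stack $\cY_0$ is the pull-back of the Springer resolution. The Springer sheaf contains the skyscraper sheaf at $0$, so $P$ contains $\IC_M$.
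\end{proof}

\subsection{Cameral curves and the upper bound for the stalks}
For $a\in B_s$ let $C_a$ be the normalization of the reduced curve $\{\lambda\in\ft\otimes\Omega(x)\mid c(\lambda)=a\}$. It may be disconnected, and $C_a/W=C$. Let $\Sigma_a\subset C$ be the finite set consisting of $x$ and the points over which two sheets of the reduced curve meet.

Functions and forms on $C_a$ are always $\ft$-valued and $W$-equivariant. We write $D_a$ for the space of holomorphic forms and put $H_a=H^1(C_a,\ft)^W$. Real and imaginary parts refer to $\ft_\bR$. The map $v\mapsto[\re v]$ identifies $D_a$ with the real classes in $H_a$.

The curve $C_a$ carries a tautological form $\lambda_a$, which is holomorphic if $s=0$. If $s\neq0$, then $C_a\to C$ has degree $|W|$ and is \'etale over $x$. In this case the only poles of $\lambda_a$ are simple poles over $x$, with residues $sw\tau$ for $w\in W$.

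Part (3) of the next lemma is a version of the description of the higher discriminants \cite{MiS} of the Hitchin map given in \cite{dCHM}.

\begin{lemma}\label{Da}
Let $s\neq0$ and $a\in B_s$.
\begin{enumerate}
\item $\dim D_a\geq m$.
\item The map $v\mapsto dc_{\lambda_a}(v)$ identifies $D_a$ with the space of those $\dot a\in T_aB_s$ for which $dc_{\lambda_a}^{-1}(\dot a)$ is square integrable.
\item At every point of $f_s^{-1}(a)$ the image of $df_s$ contains $D_a$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The locally constant functions on $C_a$ form a constructible sheaf on $C$ with first cohomology $H_a$. Its generic rank is $\rk G$ and no stalk is larger. So its Euler characteristic is at most $-2m$.

(2) Let $z$ be a coordinate at a point of $\Sigma_a-\{x\}$. Then $\lambda_a/dz$ is bounded and $v/dz=o(1/|z|)$. So $dc_{\lambda_a}(v)$ is single-valued and $o(1/|z|)$, hence holomorphic. At $x$ its components have poles of order at most $d_i-1$, so it is tangent to $B_s$. The map is injective because $dc_{\lambda_a}$ is generically invertible. Conversely, a square integrable meromorphic form is holomorphic.

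(3) Let $\cZ$ be the kernel of the differential of $\cK$. By self-duality the cokernel modulo torsion is $\cZ^\vee\otimes\Omega$. Since $C$ is a curve, $\bH^1(\cK)\to H^0(\cZ^\vee\otimes\Omega)$ is onto. A local section $\phi$ of $\cZ$ commutes with $\theta$, so it defines a meromorphic function on an open part of $C_a$. This function is holomorphic because $c(\phi)$ is. For $v\in D_a$ the scalar form $(\phi,v)$ is then holomorphic and $W$-invariant, so it descends to $C$. Thus $v\in H^0(\cZ^\vee\otimes\Omega)$. A lift of $v$ to $\bH^1(\cK)$ changes $\theta$ generically by $v$ modulo $[\fg,\theta]$. Hence $df_s$ maps it to $dc_{\lambda_a}(v)$.
\end{proof}

By the decomposition theorem, $Rf_*\bQ\cong\bigoplus_kK^k[-k]$ with $K^k[1]$ perverse. By Lemma \ref{smooth} these complexes have no vanishing cycles along any $B_s$. Hence $K^k_s:=K^k|_{B_s}$ is perverse and equals $\pH^kRf_{s*}\bQ$. Moreover, for a small ball $U$ around $a_0\in B_0$ and $s$ small compared to its radius, we have
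\begin{equation}\label{milnor}
\cH^i(K^k_0)_{a_0}\cong H^i(U\times\{s\},K^k_s),
\end{equation}
compatibly with shrinking $U$.

\begin{proposition}\label{bound}
Every perverse cohomology sheaf $K$ of $Rh_*\IC_M$ satisfies $\cH^i(K)=0$ for $i>-m$.
\end{proposition}

\begin{proof}
Since $f_s$ is proper, a covector in the singular support of $Rf_{s*}\bQ$ kills the image of $df_s$ at some point \cite[5.4.4]{KS}. By Lemma \ref{Da}(3), Theorem \ref{artin} applies to $K^k_s$. The restriction map in that theorem is an isomorphism by \eqref{milnor}. Hence $\cH^i(K_0^k)=0$ for $i>-m$. By Lemma \ref{summand}, $K$ is a summand of some $K^k_0$.
\end{proof}

\subsection{A non-zero class in the extremal degree}
Put $b_\nu=c_1(\cL_\nu)\in H^2(\cY)$. The first step of the next proof is also found in \cite[Lemma 5.9]{Su}.

\begin{lemma}\label{perversity}
Let $u\in H^{2j}(\cY_0)$ be a polynomial in the $b_\nu$. If $u$ has a non-zero component in a direct summand $P'$ of $P$, then $\ord(Rh_*P')\leq r-j$.
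\end{lemma}

\begin{proof}
Let $s\neq0$ and $a\in B_s$. If $W'$ is the stabilizer of a component of $C_a$, the residue theorem for $\lambda_a$ shows that a conjugate of $\tau$ is orthogonal to $\ft^{W'}$. Hence $\ft^{W'}=0$, and every locally constant function on $C_a$ is zero.

Where $\theta$ is regular semisimple, it reduces the universal bundle on $f_s^{-1}(a)\times C_a$ to the maximal torus. The Chern class of this reduction on $f_s^{-1}(a)\times\{p\}$ is a locally constant equivariant function of $p$ with values in $H^2(f_s^{-1}(a))\otimes\ft$. So it vanishes. Taking $p$ over $x$, we see that the $b_\nu$ vanish on the fibres of $f_s$.

Thus $b_\nu|_{\cY_s}$ comes from the ordinary truncation of $Rf_{s*}\bQ$ in degrees $\leq1$. So our polynomial, viewed on $\cY_s$, comes from the truncation in degrees $\leq j$. This truncation lies in ${}^pD^{\leq j+r}$. Hence the components of the polynomial in $H^{2j-k}(B_s,K_s^k)$ vanish for $k>j+r$.

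By \eqref{milnor} for $a_0=0$, the map $H^*(\cB,K^k)\to H^*(B_s,K^k_s)$ is injective for small $s$. So the same components vanish on $\cY$ and on $\cY_0$. Perverse truncation respects direct sums. Therefore some perverse cohomology sheaf of $Rh_*P'$ has non-zero cohomology in a degree $2j-k\geq j-r$.
\end{proof}

Let $N\subset M$ and $\widetilde N\subset\cY_0$ be the loci $\theta=0$. The stack $\widetilde N$ is smooth and proper of dimension $r$.

\begin{lemma}\label{witten}
There are a homogeneous polynomial $u$ of degree $j\geq r-m$ in the $b_\nu$ and a class $\eta\in H^*(M_x)$ such that $\int_{\widetilde N}u\,\pi^*\eta\neq0$.
\end{lemma}

\begin{proof}
The stack $\widetilde N$ parametrizes stable parabolic bundles with small weight $\eps\tau$. Let $G_c$ be the simply connected compact form of $G$, with maximal torus $T_c$. By the Mehta--Seshadri theorem for principal bundles \cite{BR}, $\widetilde N$ is, up to a finite covering, the symplectic orbifold
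$$N_\mu=\Big\{(A_i,A_i')\in G_c^{2g}\ \Big|\ \prod[A_i,A'_i]=\exp\mu\Big\}/T_c .$$
Here $\exp\mu$ is the product of $\exp(\eps\tau)$ and a central element determined by $d$. The $b_\nu$ become the Chern classes of the natural $T_c$-bundle. The class of the symplectic form $\omega$ is a linear combination of the $b_\nu$ and of the class of the determinant line bundle, which comes from $M_x$.

Witten's formula \cite{Wi,MW}, combined with Weyl's character and dimension formulas, says that near this value of $\mu$
$$\int_{N_\mu}e^\omega=\mathrm{const}\cdot\sum_{\nu}\frac{e^{2\pi i(\nu,\mu)}}{\prod_{\alpha\in R^+}(\alpha,\nu)^{2g-1}}.$$
The sum runs over all regular weights, and the constant is non-zero. By the Duistermaat--Heckman theorem, differentiating the left side in the direction $\alpha$ inserts a non-zero multiple of $b_\alpha$. So $\int_{N_\mu}e^\omega\prod_{\alpha}b_\alpha^{2g-1}$ is a non-zero multiple of the distribution $\sum_{\nu\text{ regular}}e^{2\pi i(\nu,\mu)}$.

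Apply inclusion--exclusion to the intersections $X$ of root hyperplanes. For $X\neq0$, the sum over all weights in $X$ is supported on a locally finite union of proper affine subspaces. So for general $\mu$ the distribution equals the value of the M\"obius function at $X=0$. This is non-zero, as for every geometric lattice. Hence $\int_{\widetilde N}\omega^m\prod_\alpha b_\alpha^{2g-1}\neq0$. The product has degree $r-m$, and the lemma follows by expanding $\omega^m$.
\end{proof}

\subsection{The summands seen by the moduli space of bundles}
Let $e\in N$ be given by a polystable bundle $\cE$. Put $H=\Aut(\cE)\subset G$ and $E=H^1(C,\ad\cE)$, and let $\fs=[\fh,\fh]$. The $H$-isotypic components of $\ad\cE$ have degree $0$. So Riemann--Roch gives an isomorphism of $H$-modules
\begin{equation}\label{RR}
E\cong\fh\oplus\fg^{\oplus(g-1)}.
\end{equation}

By Luna's slice theorem \cite{Lu}, the smooth variety of semistable bundles with a trivialization at $x$ is isomorphic to $G\times^HE$, locally over $N$ near $e$. Its cotangent bundle is the space of trivialized pairs with semistable underlying bundle, and the moment map is the residue. These pairs account for a neighbourhood of $N$ in $M_x$. Hence, near $e$, the map $\pi$ is isomorphic to
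\begin{equation}\label{model}
[\mu^{-1}(0)^{ss}/H]\longrightarrow T^*(G\times^HE)/\!\!/G,
\end{equation}
where $\mu\colon T^*E\times T^*\Fl\to\fh^*$ is the moment map. This model splits off the factor $T^*E^H$. The orbit type stratum of $N$ through $e$ corresponds to $E^H$.

\begin{lemma}\label{fibre}
We have $\dim\pi^{-1}(e)\leq r-\dim E^{H^\circ}-(g-1)\rk\fs$.
\end{lemma}

\begin{proof}
Let $\bG_m$ act with weight $1$ on $E\oplus E^*$ and with weight $2$ on the fibres of $T^*\Fl$. This action preserves the proper stack $\pi^{-1}(e)$, and the symplectic form has weight $2$. Take a general point of a component of $\pi^{-1}(e)$, and let $T$ be the tangent space to the source of \eqref{model} at its limit for $t\to\infty$. Then $T$ is graded by rational weights, with $T_k\cong T_{2-k}^*$. So the component has dimension at most
$$\dim T_{\leq0}\leq r-\tfrac12\dim T_1.$$

At the limit point the action is compensated by a rational cocharacter of $H$, which grades $\fh$ and $E$. The space $T$ is the only cohomology of the complex
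$$\fh\longrightarrow E\oplus E^*\oplus T(T^*\Fl)\longrightarrow\fh^*.$$
Here the weights on $E\oplus E^*$ are shifted by $1$ and those on $\fh^*$ by $2$. Hence $\frac12\dim T_1\geq\dim E_0-\dim\fs_1$. By \eqref{RR} we have $\dim E_0\geq\dim E^{H^\circ}+g\dim\fs_0$. By Vinberg's theorem \cite{Vi} the group with Lie algebra $\fs_0$ has an open orbit in $\fs_1$, so $\dim\fs_1\leq\dim\fs_0$. Finally $\dim\fs_0\geq\rk\fs$.
\end{proof}

Let $L\subset G$ be a Levi subgroup with centre of dimension $k$, and consider a reduction of a polystable bundle to $L$. Fixing its determinant gives a moduli space $M_{L'}$ of Higgs bundles for $L'=[L,L]$, in the sense of our conventions. Put $M_L=M_{L'}\times(T^*\Pic^0_C)^k$. Twisting by bundles for $Z(L)^\circ$ and extending the structure group defines a map $q\colon M_L\to M$. It covers a finite map of Hitchin bases, so it is proper. Proposition \ref{bound} for $L'$ gives
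\begin{equation}\label{levi}
\ord(Rh_*Rq_*\IC_{M_L})\geq\rk(L')(g-1)+gk=m+k.
\end{equation}

\begin{proposition}\label{seen}
Let $P'$ be a simple summand of $P$ with $H^0_N(M_x,P')\neq0$. Then $P'$ is a summand of $Rq_*\IC_{M_L}$ for some such $M_L$.
\end{proposition}

\begin{proof}
By Lemma \ref{fibre} we have $\dim\pi^{-1}(N)\leq r$. So a non-zero class
$$z\in H^0_N(M_x,P')\subset H_{2r}(\pi^{-1}(N))$$
is a linear combination of $r$-dimensional components. Among those which occur, choose one whose image $Y\subset N$ is maximal, and let $e\in Y$ be general. Then $\dim Y\leq\dim E^H$ and $\dim\pi^{-1}(e)\geq r-\dim Y$. Lemma \ref{fibre} shows that $H^\circ$ is a torus, that $E^H=E^{H^\circ}$, and that $Y=E^H$ near $e$.

The torus $H^\circ$ reduces $\cE$ to $L=Z_G(H^\circ)$, and $H^\circ=Z(L)^\circ$. For the corresponding space $M_L$ we have $\dim M_L=2\dim E^H$. Near $e$, the image $q(M_L)$ consists of the Higgs bundles fixed by $H^\circ$, so it equals $T^*E^H$. The locus $N_L\subset M_L$ of zero Higgs fields maps onto $Y$.

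Near $e$ the cycle $z$ lies over $Y$, so it is a non-zero class in $H^0_Y(P')$. In the model \eqref{model}, $P'$ is the exterior product of the constant perverse sheaf on $T^*E^H$ and a perverse sheaf on the other factor. The latter therefore has non-zero costalk in degree $0$ at the vertex. This means that, locally, $P'$ has a subobject with support $T^*E^H$. As $P'$ is simple, its support is $S=q(M_L)$.

Let $S^\circ\subset S$ be the largest smooth open subset on which $P'$ is a shifted local system $\cL$. It is $\bG_m$-stable and contains $e$. The class $z$ gives a non-zero section of $\cL$ over a dense open subset $Y^\circ\subset Y\cap S^\circ$. The Higgs bundles whose underlying bundle is stable and maps to $Y^\circ$ form a dense open subset of $M_L$. This subset maps to $S^\circ$, and scaling retracts it onto its intersection with $N_L$. So $q^*\cL$ has a non-zero section on it. As $q$ is generically finite and $\cL$ is simple, $\cL$ is generically a summand of $q_*\bQ$. The decomposition theorem finishes the proof.
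\end{proof}

\subsection{Proof of Theorems \ref{main} and \ref{stalks}}
By Propositions \ref{order} and \ref{bound} it remains to show that $\ord(Rh_*\IC_M)\leq m$.

Write $P=\bigoplus P_i$ with $P_i$ simple, and $[\widetilde N]=\sum z_i$ with $z_i\in H^0_N(M_x,P_i)$. Take $u$ and $\eta$ as in Lemma \ref{witten}. Then $u\,\pi^*\eta$ pairs non-trivially with some $z_i$. Poincar\'e duality identifies $P$ with the sum of the Verdier duals $P_i^\vee$, and $\eta$ respects this decomposition. So $u$ has a non-zero component in $P_i^\vee$, and Lemma \ref{perversity} gives $\ord(Rh_*P_i^\vee)\leq m$.

By Proposition \ref{seen}, $P_i$ is a summand of a self-dual complex $Rq_*\IC_{M_L}$, and hence so is $P_i^\vee$. Now \eqref{levi} forces $k=0$. Thus $L=G$ and $P_i^\vee\cong\IC_M$. \qed

\begin{corollary}
Let $\Lambda\subset\cA$ be a general affine subspace. The restriction $\IH^*(M)\to\IH^*(h^{-1}(\Lambda))$ is injective if and only if $\Lambda$ has codimension at most $m$.
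\end{corollary}

\begin{proof}
Let $K$ be perverse and let $\Lambda$ be general of codimension $k$. Then $H^i(\cA,K)\to H^i(\Lambda,K)$ is injective for $i\leq-k$ and zero for $i>-k$ \cite[Theorem 4.1.1]{dCM}. Apply Theorem \ref{stalks}.
\end{proof}

\section{Morse theory on the Hitchin base}

In this section $s\geq0$ is real. Pairing two forms on $C_a$ by the Killing form gives a $W$-invariant two-form, which we integrate over $C$. We write
$$\alpha\cup\alpha'=\int_C(\alpha\wedge\alpha'),\qquad\|\alpha\|^2=\alpha\cup*\bar\alpha .$$
The norm of a class in $H_a$ is that of its harmonic representative. On $D_a$ the real scalar product is $\langle v,v'\rangle=2\re v\cup\im v'$. We will use that the fibres of $c\colon\ft\to\fc$ vary H\"older continuously, uniformly on compact sets.

\subsection{Comparing forms on nearby cameral curves}\label{transport}
Fix a point $a_1$ of some $B_s$ and a compact subset of $C-\Sigma_{a_1}$. For $a$ near $a_1$, each point of $C_a$ over this subset has a unique nearest point of $C_{a_1}$ in its fibre. Closed forms on $C_{a_1}$ supported over the subset can therefore be pulled back to $C_a$. We keep the same name for them. Their norms and cup products do not change.

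For such a form $\alpha$, the function $a\mapsto\alpha\cup\lambda_a$ is holomorphic. Indeed, on a sheet of $C_{a_1}$ with stabilizer $W'$, the form $\alpha$ takes values in $\ft^{W'}$. So only the projection of $\lambda_a$ to $\ft^{W'}$ matters. This projection is holomorphic in $a$, because $\ft/W'\to\fc$ is \'etale at points with stabilizer $W'$.

For $v\in D_{a_1}$ let $\int v$ denote the local primitives vanishing at the points over $\Sigma_{a_1}$. Let $\kappa_\eps=\kappa(z/\eps)$ be cut-off functions around the points of $\Sigma_{a_1}$, equal to $1$ for $|z|\leq\eps$ and to $0$ for $|z|\geq2\eps$. Put
$$v^\eps:=v-d\big(\kappa_\eps\textstyle\int v\big).$$
This closed form vanishes near $\Sigma_{a_1}$, so it can be pulled back to $C_a$. Its class in $H_a$ is the same for all $\eps$ for which the pull-back is defined. Since $\|d\kappa_\eps\|$ is constant, $\|v-v^\eps\|$ is bounded by a positive power of $\eps$.

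\begin{lemma}\label{isometry}
For $a$ near $a_1$ define an $\bR$-linear map $I_a\colon D_{a_1}\to D_a$ by $[\im I_av]=[\im v^\eps]$. Then $I_{a_1}=1$, and $I_a^*I_a\to1$ for $a\to a_1$.
\end{lemma}

\begin{proof}
Harmonic forms minimize the norm, and $\eps$ can be taken arbitrarily small. Hence $\limsup\|I_av\|\leq\|v\|$. Cup products are preserved, so
$$\|v\|^2=2\im I_a(iv)\cup\im I_av\leq\|I_a(iv)\|\,\|I_av\|.$$
Thus $\|I_av\|\to\|v\|$ for every $v$.
\end{proof}

\begin{lemma}\label{variation}
Let $a(u)$ be a $C^1$ arc in $B_s$ along which the degree of $C_a\to C$ is constant and the points of $\Sigma_a$ are distinct $C^1$ functions of $u$. Then $v=\partial_u\lambda_{a(u)}$ lies in $D_{a(u)}$. Its periods are the derivatives of those of $\lambda_{a(u)}$, and $v\neq0$ if $\dot a\neq0$.
\end{lemma}

\begin{proof}
Only the regularity of $v$ over $\Sigma_a$ needs proof. Near a point $p(u)\neq x$ of $\Sigma_a$, write $z-p(u)=\zeta^k$ and $\lambda=\phi(u,\zeta)\,dz$. The function $\phi$ is holomorphic in $\zeta$, and $C^1$ in $u$ by Cauchy's formula. Differentiating at fixed $z$ gives
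$$v=(k\zeta^{k-1}\partial_u\phi-\dot p\,\partial_\zeta\phi)\,d\zeta.$$
Near $x$ we have $\lambda=\phi(u,\zeta)\,dz/z$, and $\phi(u,0)$ is constant.
\end{proof}

\subsection{The area function and its minimum}
With a coordinate $z$ at $x$, define for $a\in B_s$
$$F(a)=\lim_{\eps\to0}\Big(\int_{C-\{|z|<\eps\}}(\re\lambda_a\wedge\im\lambda_a)+2\pi s^2|\tau|^2\log\eps\Big).$$
The unit disc around $x$ contributes the integral of $(|z\lambda_a/dz|^2-s^2|\tau|^2)/|z|^2$. By H\"older continuity and dominated convergence, $F$ is continuous in $(a,s)$.

Let $a_0\in B_0$ be the point of Theorem \ref{artin}, and put $\beta=\lambda_{a_0}^{\eps}$ for a fixed small $\eps$. Near $(a_0,0)$ we define
$$\Phi(a):=F(a)-2\re\beta\cup\im\lambda_a.$$
The second term is pluriharmonic. For $a_0=0$ it vanishes, and the next proposition is then obvious.

\begin{proposition}\label{minimum}
The restriction of $\Phi$ to $B_0$ has a strict local minimum at $a_0$.
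\end{proposition}

\begin{proof}
Put $\delta(a)=[\lambda_a]-[\beta]\in H_a$. We first note that
\begin{equation}\label{decay}
\|\delta(a)\|=O(|a-a_0|^\gamma)\quad\text{for some }\gamma>0.
\end{equation}
To see this, let $\eps$ be a small positive power of $|a-a_0|$. Outside the $\eps$-discs around $\Sigma_{a_0}$, the sheets of $C_{a_0}$ are separated by a fixed power of $\eps$. By H\"older continuity, $\lambda_{a_0}^\eps$ can then be pulled back to $C_a$, and outside the discs $\|\lambda_a-\lambda_{a_0}\|$ is bounded by a positive power of $|a-a_0|$. Inside the discs $\lambda_a/dz=O(|z|^{-1+1/|W|})$, uniformly in $a$. Together with the bound for $\|\lambda_{a_0}-\lambda^\eps_{a_0}\|$, this proves \eqref{decay}.

Stratify $B_0$ by finitely many smooth algebraic varieties $S$, one of which is $\{a_0\}$, so that over each of them the $C_a$ form a smooth family and the $\Sigma_a$ form a finite \'etale cover. On $S$ the spaces $H_a$ form a polarized variation of Hodge structure of weight one. Near $a_0$ the class $[\beta]$ is a flat section.

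\emph{Step 1: analytic arcs.} Let $a(u)$ be a holomorphic disc with $a(0)=a_0$, which for $u\neq0$ lies in a stratum $S\neq\{a_0\}$. Assume that the monodromy is unipotent, with logarithm $N$. We show that $\Phi(a(u))$ increases strictly for small real $u>0$.

In a flat frame write $\delta=\exp(\frac{\log u}{2\pi i}N)\psi(u)$, with $\psi$ single-valued and holomorphic. By Schmid's estimates \cite[\S6]{Sch}, $\|\delta\|$ and $|\psi|$ agree up to a power of $\log(1/|u|)$, and the operator norm of $N$ tends to $0$. By Lemma \ref{variation}, $\partial_u\delta$ is the class of a form $v\in D_{a(u)}$ which is not identically zero. So \eqref{decay} shows that $\psi$ vanishes at $0$ to a finite order $k\geq1$. Differentiating gives $u[v]=k\delta+o(\|\delta\|)$. For real $u$ we obtain
$$u\,\partial_u\Phi=2\re\delta\cup\im(uv)=\big(\tfrac1k+o(1)\big)\|uv\|^2>0.$$

\emph{Step 2: reduction to arcs.} Suppose that $\Phi\leq\Phi(a_0)$ on a sequence converging to $a_0$ in a stratum $S\neq\{a_0\}$. Pass to a finite cover of $S$ with unipotent local monodromy, and to a normal crossing model which is proper over $\overline S$. We may assume that the lifted sequence converges to the origin of a polydisc with boundary $t_1\cdots t_l=0$.

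The section $[\lambda_a]$ has bounded norm. So it equals $\exp(\sum\frac{\log t_j}{2\pi i}N_j)\psi(t)$ with $\psi$ holomorphic on the polydisc. By the Picard--Lefschetz formula, $N_iN_j=0$ and $\psi\cup N_j\bar\psi\geq0$. Since $F=\frac i2\lambda_a\cup\bar\lambda_a$, we get
$$\Phi-\Phi(a_0)=\mu_0+\sum_{j=1}^l\mu_j\log(1/|t_j|),$$
where all $\mu_j$ are real analytic and $\mu_1,\dots,\mu_l\geq0$.

It follows that the origin lies in the closure of the semianalytic set
$$\{(t,\eps)\mid t_1\cdots t_l\neq0,\ \eps>0,\ \mu_1+\dots+\mu_l+\eps\mu_0\leq0\}.$$
The curve selection lemma gives a real analytic arc $(t(u),\eps(u))$ which starts at the origin and lies in this set for $u>0$. Along it $\mu_0\leq0$ and $\eps\log|t_j|\to0$. Hence $\Phi\leq\Phi(a_0)$ for small $u$. The arc $t(u)$ extends to a holomorphic disc, so this contradicts Step 1.
\end{proof}

\subsection{Critical points}
Fix $s>0$ and a closed ball in $B_s$ near which $\Phi$ is defined. The residues of $\lambda_a$ are real, so $\re\lambda_a$ is exact near the poles and defines a class in $H_a$. Let $V_a\in D_a$ be the form with
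$$[\re V_a]=[\re\lambda_a]-[\re\beta].$$
Differentiating $\Phi$ formally under the integral in a direction $v\in D_a$ gives
\begin{equation}\label{gradient}
2\re(\lambda_a-\beta)\cup\im v=\langle V_a,v\rangle,
\end{equation}
where the equality is Stokes' theorem. We call $V_a$ the \emph{gradient} of $\Phi$.

Near any point $a_1$ define $y(a):=I_a^*V_a\in D_{a_1}$. Then $\langle y(a),v\rangle=2\re(\lambda_a-\beta)\cup\im v^\eps$. So $y$ is a smooth map, and
\begin{equation}\label{y}
y(a_1)=V_{a_1},\qquad dy_a|_{D_a}=I_a^*.
\end{equation}

\begin{lemma}\label{finite}
The set of $a$ with $V_a=0$ is finite. On its complement $\|V_a\|$ is locally bounded away from zero.
\end{lemma}

\begin{proof}
The second claim follows from \eqref{y} and Lemma \ref{isometry}.

For a semialgebraic family of functions, the set of parameters where the function is integrable and the value of the integral are definable in the o-minimal structure $\bR_{\mathrm{an},\exp}$ \cite{CLR,vdDM}. By Lemma \ref{Da}(2), the family of spaces $D_a$ is therefore definable. So is the function \eqref{gradient}, since the term involving $\beta$ is real analytic. Hence the zero set of $V$ is definable.

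If it were infinite, it would contain an arc as in Lemma \ref{variation} with $\dot a\neq0$. Along this arc the periods of $\re\lambda_a$ equal those of $\re\beta$, which are constant. So the non-zero holomorphic form $v$ would satisfy $[\re v]=0$, which is impossible.
\end{proof}

To smooth $F$ we will use the following approximation of $|\lambda|^2$.

\begin{lemma}\label{smoothing}
There are smooth plurisubharmonic functions $\rho_n$ on $\fc$, invariant under $U(1)\subset\bG_m$, such that $\rho_n(c(\lambda))-|\lambda|^2$ and its first derivatives tend to $0$ uniformly on $\ft$. On the regular part of $\ft$ all its derivatives tend to $0$ locally uniformly.
\end{lemma}

\begin{proof}
Let $\Pi$ be the orthogonal projection onto $W$-invariant tensors, and put
$$\Theta_W(\lambda)=\sum_{w\in W}e^{(\lambda,w\bar\lambda)}=|W|\sum_{k\geq0}\frac{|\Pi(\lambda^{\otimes k})|^2}{k!}>0.$$
The first sum is a holomorphic function of $(c(\lambda),c(\bar\lambda))$. The second is a sum of squared moduli of invariant polynomials. So $\log\Theta_W$ is smooth and plurisubharmonic on $\fc$.

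Put $\vartheta=e^{-|\lambda|^2}\Theta_W$. Its $w$-th term has modulus $e^{-|w\lambda-\lambda|^2/2}$, and the exponent of this term has derivative of norm at most $2|w\lambda-\lambda|$. So $\vartheta$ and $d\vartheta$ are bounded.

The function $\vartheta$ is also bounded away from $0$. Indeed, any sequence has a subsequence $\lambda_i$ along which each $w\lambda_i-\lambda_i$ either converges or tends to infinity. The $w$ of the first kind form a subgroup $W'$. The components of $\lambda_i$ orthogonal to $\ft^{W'}$ converge to some $\lambda'$. Then $\vartheta(\lambda_i)\to e^{-|\lambda'|^2}\Theta_{W'}(\lambda')>0$.

Now take $\rho_n=\frac1n\log\Theta_W(\sqrt n\lambda)=|\lambda|^2+\frac1n\log\vartheta(\sqrt n\lambda)$. On the regular part the terms with $w\neq1$ decay exponentially, together with all their derivatives.
\end{proof}

\subsection{Proof of Theorem \ref{artin}}
By Proposition \ref{minimum} and the continuity of $\Phi$, for $U,U',s$ as in the theorem we have
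$$\sup_{U'\times\{s\}}\Phi<\min_{\partial U\times\{s\}}\Phi.$$
We drop $s$ from the notation and work near $X=\overline U\times\bP^m$. Let $\varphi$ be a Morse function on $\bP^m$. If $\varphi$ is small, every function $\Psi$ uniformly close to $\Phi+\varphi$ satisfies
\begin{equation}\label{gap}
\sup_{U'\times\bP^m}\Psi<\min_{\partial U\times\bP^m}\Psi.
\end{equation}

Choose holomorphic coordinates $\xi$ centred at the critical points of $\varphi$, and a Riemannian metric on $\bP^m$ which is Euclidean in them. A smooth function, or the sum of $\Phi$ and a smooth function, has a gradient in $D_a\oplus T\bP^m$ at each point. We call its norm the \emph{slope}.

The norm on $D_a$ dominates a fixed norm on $T_aB_s$, uniformly on $\overline U$, as one sees locally by integrating over a disc that avoids $\Sigma_a$. So a $C^1$-small perturbation changes the slope uniformly little. By Lemma \ref{finite}, the slope of $\Phi+\varphi$ vanishes on a finite set $Z$ and is locally bounded away from zero elsewhere.

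\medskip\noindent\emph{Step 1: changing the function near $Z$.}
Let $p=(a_1,0)\in Z$. Near $p$ we have the smooth map $\zeta=(y,\xi)$ to the complex vector space $T=D_{a_1}\oplus\bC^m$. By \eqref{y}, $\zeta(p)=0$, and $d\zeta_p$ restricts to the identity on $T$. Put
$$q(\zeta)=\tfrac12\|y\|^2+\varphi(\xi).$$
This function has a non-degenerate critical point at $0$. Its index is at most $2m$, and $2m\leq\dim_\bC T$ by Lemma \ref{Da}(1).

On $T$ there are non-degenerate real quadratic forms of any index $\leq\dim_\bC T$ with arbitrarily large Levi form, namely the multiples of $\sum\big(2(\re\zeta_i)^2\pm(\im\zeta_i)^2\big)$. So there is an $\bR$-linear map $A$ with $\det A>0$ such that $q\circ A-\frac12\|y\|^2$ is strictly plurisubharmonic at $0$. Choose a diffeomorphism $\sigma$ of $T$ which equals $A$ near $0$ and the identity outside the unit ball. For small $\eps$ put
$$\psi_\eps(\zeta)=q\big(\eps\,\sigma(\zeta/\eps)\big)-q(\zeta).$$
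This function is supported in $|\zeta|\leq\eps$. There are constants $c_1,c_2>0$ independent of $\eps$ such that, on a fixed neighbourhood of $0$,
$$|\nabla(q+\psi_\eps)|\geq c_1|\zeta|,\qquad|\nabla\psi_\eps|\leq c_2|\zeta|.$$

By \eqref{y}, the gradient of $\Phi+\varphi+\psi_\eps(\zeta)$ is $(V_a+I_a\nabla_y\psi_\eps,\ \nabla\varphi+\nabla_\xi\psi_\eps)$. The map $I_a^*\oplus1$ sends it to
$$\nabla(q+\psi_\eps)+\big((I_a^*I_a-1)\nabla_y\psi_\eps,\,0\big).$$
By Lemma \ref{isometry} there is a neighbourhood $O$ of $p$, independent of $\eps$, on which the slope is at least $c_1|\zeta|/4$. On $O$ it is also at least $\|V_a\|-2c_2|\zeta|$. So it is at least a constant multiple of $\|V_a\|+|\zeta|$.

Shrink $O$ so that it contains no other point of $Z$, and let $\kappa$ be a cut-off function supported in $O$ and equal to $1$ near $p$. For $\eps\to0$ the function $\kappa\,\psi_\eps(\zeta)$ tends to $0$ in $C^1$. Add such a function to $\Phi+\varphi$ for every $p\in Z$, with disjoint supports and $\eps$ small, and call the result $\Psi$. Then the slope of $\Psi$ is locally bounded away from zero outside $Z$.

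\medskip\noindent\emph{Step 2: the Levi form.}
Near $p$ we have $\Psi=\Phi+q(A\zeta)-\frac12\|y\|^2$. Let $\Delta\subset C$ be a union of small discs around the points of $\Sigma_{a_1}-\{x\}$, and let $F_\Delta$ be the contribution of $\Delta$ to $F$. Then $\Psi-F_\Delta$ is smooth near $p$. Its Levi form at $p$ is the sum of
$$\tfrac12\big\|dc_{\lambda_{a_1}}^{-1}(\dot a)\big\|^2_{C-\Delta}$$
and a fixed Hermitian form which is positive definite on the subspace $T$.

When $\Delta$ shrinks, the first term increases. By Lemma \ref{Da}(2) it tends to infinity on every vector outside $T$. By compactness of the unit sphere, we can therefore choose $\Delta$ so that $\Psi-F_\Delta$ is strictly plurisubharmonic near $p$.

\medskip\noindent\emph{Step 3: smoothing.}
Choose a disc around $x$ whose closure contains no other point of $\Sigma_a$ for any $a\in\overline U$. Its contribution to $F$ is smooth. On the rest of $C$ choose a conformal metric, and replace the integrand $|\lambda_a|^2\,d\mathrm{vol}$ of $F$ by $\rho_n(a)\,d\mathrm{vol}$. This turns $\Psi$ into a smooth function $\Psi_n$.

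By Lemma \ref{smoothing}, $\Psi_n\to\Psi$ uniformly. By the same lemma, \eqref{gradient} and the Cauchy--Schwarz inequality, the gradients in $D_a\oplus T\bP^m$ also converge uniformly. Near $p\in Z$ the contribution of $\Delta$ to $\Psi_n$ is plurisubharmonic, and the rest converges in $C^2$ to $\Psi-F_\Delta$.

Hence, for large $n$, the function $\Psi_n$ is strictly plurisubharmonic on a fixed neighbourhood of $Z$, and its slope is bounded away from zero on the rest of $X$. These properties and \eqref{gap} persist under $C^2$-small perturbations. By \cite[Part I, 2.2]{GM} we may thus assume that $\Psi_n$ is a stratified Morse function for a complex Whitney stratification adapted to the perverse sheaf $K'=K\boxtimes\bQ_{\bP^m}[m]$.

\medskip\noindent\emph{Step 4: conclusion.}
At a critical point of index $k$ on a stratum $S$, the Morse group of $K'$ is concentrated in degree $k-\dim_\bC S$ \cite[Part II, 6.A]{GM}. It is zero unless $d\Psi_n$ lies in the singular support of $K'$. In that case the hypothesis on $K$ shows that the slope vanishes. So $\Psi_n$ is strictly plurisubharmonic at the point, and $k\leq\dim_\bC S$. Thus all Morse groups lie in degrees $\leq0$.

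By \eqref{gap} there is a compact sublevel set $X'$ of $\Psi_n$ with $U'\times\bP^m\subset X'\subset U\times\bP^m$. We have shown that $H^j(X',K')=0$ for $j>0$. So the restriction
$$H^j(U\times\bP^m,K')\longrightarrow H^j(U'\times\bP^m,K')$$
is zero for $j>0$. Its K\"unneth component belonging to $H^{2m}(\bP^m)$ is the map $H^{j-m}(U,K)\to H^{j-m}(U',K)$. This proves Theorem \ref{artin}. \qed

\begin{thebibliography}{99}
\bibitem{BBD} A. Beilinson, J. Bernstein, P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).
\bibitem{BL} J. Bernstein, V. Lunts, \emph{Equivariant sheaves and functors}, Lecture Notes in Math. 1578, Springer, 1994.
\bibitem{BR} U. Bhosle, A. Ramanathan, \emph{Moduli of parabolic $G$-bundles over Riemann surfaces}, Math. Z. 202 (1989).
\bibitem{BiR} I. Biswas, S. Ramanan, \emph{An infinitesimal study of the moduli of Hitchin pairs}, J. London Math. Soc. 49 (1994).
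\bibitem{CLR} G. Comte, J.-M. Lion, J.-P. Rolin, \emph{Nature log-analytique du volume des sous-analytiques}, Illinois J. Math. 44 (2000).
\bibitem{dCFFM} M. A. de Cataldo, R. Fringuelli, A. Fernandez Herrero, M. Mauri, \emph{Hitchin fibrations are Ng\^o fibrations}, arXiv:2502.04966.
\bibitem{dCHM} M. A. de Cataldo, J. Heinloth, L. Migliorini, \emph{A support theorem for the Hitchin fibration: the case of $GL_n$ and $K_C$}, arXiv:1906.09582.
\bibitem{dCM} M. A. de Cataldo, L. Migliorini, \emph{The perverse filtration and the Lefschetz hyperplane theorem}, Ann. of Math. 171 (2010).
\bibitem{vdDM} L. van den Dries, C. Miller, \emph{On the real exponential field with restricted analytic functions}, Israel J. Math. 85 (1994).
\bibitem{EO} B. Eynard, S. Oukassi, \emph{Existence of Boutroux curves, $g$-functions and spectral networks from Newton's polygon}, arXiv:2411.11608.
\bibitem{GM} M. Goresky, R. MacPherson, \emph{Stratified Morse theory}, Springer, 1988.
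\bibitem{Ha} T. Hausel, \emph{Vanishing of intersection numbers on the moduli space of Higgs bundles}, Adv. Theor. Math. Phys. 2 (1998).
\bibitem{HMMS} T. Hausel, A. Mellit, A. Minets, O. Schiffmann, \emph{$P=W$ via $\mathcal H_2$}, arXiv:2209.05429.
\bibitem{HRV} T. Hausel, F. Rodriguez-Villegas, \emph{Mixed Hodge polynomials of character varieties}, Invent. Math. 174 (2008).
\bibitem{He} J. Heinloth, \emph{The intersection form on moduli spaces of twisted $PGL_n$-Higgs bundles vanishes}, Math. Ann. 365 (2016).
\bibitem{Hi} N. Hitchin, \emph{The moduli space of complex Lagrangian submanifolds}, Asian J. Math. 3 (1999).
\bibitem{KS} M. Kashiwara, P. Schapira, \emph{Sheaves on manifolds}, Springer, 1990.
\bibitem{Lu} D. Luna, \emph{Slices \'etales}, M\'em. Soc. Math. France 33 (1973).
\bibitem{MS} D. Maulik, J. Shen, \emph{The $P=W$ conjecture for $GL_n$}, Ann. of Math. 200 (2024).
\bibitem{MM} M. Mauri, L. Migliorini, \emph{Hodge-to-singular correspondence for reduced curves}, arXiv:2205.11489.
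\bibitem{MW} E. Meinrenken, C. Woodward, \emph{Moduli spaces of flat connections on 2-manifolds, cobordism, and Witten's volume formulas}, in: Advances in geometry, Progr. Math. 172, Birkh\"auser, 1999.
\bibitem{Me} A. Mellit, \emph{Cell decompositions of character varieties}, arXiv:1905.10685.
\bibitem{MiS} L. Migliorini, V. Shende, \emph{Higher discriminants and the topology of algebraic maps}, Algebr. Geom. 5 (2018).
\bibitem{Sch} W. Schmid, \emph{Variation of Hodge structure: the singularities of the period mapping}, Invent. Math. 22 (1973).
\bibitem{Si} C. Simpson, \emph{Moduli of representations of the fundamental group of a smooth projective variety II}, Publ. Math. IH\'ES 80 (1994).
\bibitem{Su} T. Su, \emph{The $P=W$ conjecture for reductive groups}, arXiv:2611.39492.
\bibitem{TW} C. Teleman, C. Woodward, \emph{The index formula for the moduli of $G$-bundles on a curve}, Ann. of Math. 170 (2009).
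\bibitem{Vi} E. B. Vinberg, \emph{The Weyl group of a graded Lie algebra}, Math. USSR-Izv. 10 (1976).
\bibitem{Wi} E. Witten, \emph{On quantum gauge theories in two dimensions}, Comm. Math. Phys. 141 (1991).
\end{thebibliography}
\end{document}
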